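\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\bigo}{\mathcal{O}}
\newcommand{\tildeo}{\widetilde{\mathcal{O}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\ii}{\mathrm{i}}

\title{Pattern matching with $k$ mismatches\\ below the square-root trade-off}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In $k$-mismatch pattern matching we align a pattern of length $m$ with a text of length $n$ in all possible ways, and ask for the exact Hamming distance wherever it is at most $k$. Gawrychowski and Uzna\'nski solved the problem in $\tildeo(n+nk/\sqrt m)$ time, and later work has removed only logarithmic factors. We give a deterministic algorithm running in $\tildeo(n+n(k/\sqrt m)^{1-\eps})$ time, for a small absolute constant $\eps>0$. This is a polynomial improvement for every $k\ge m^{1/2+\Omega(1)}$. In particular, all text-to-pattern Hamming distances can be computed in $\bigo(nm^{1/2-\Omega(1)})$ time, which lowers the exponent in Abrahamson's bound from 1987. The algorithm combines non-rigidity of the Fourier matrix with rectangular matrix multiplication.
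\end{abstract}

\section{Introduction}

Searching a text for fragments that resemble a given pattern is one of the oldest tasks in string algorithms, and the simplest measure of resemblance is the number of mismatching positions. Let the text have length $n$ and the pattern length $m$. Fischer and Paterson~\cite{FP} counted the mismatches at all alignments with one convolution per letter, in $\tildeo(n\sigma)$ time for an alphabet of size $\sigma$. Abrahamson~\cite{Abr} and Kosaraju~\cite{Kos} reserved convolution for frequent letters and obtained $\bigo(n\sqrt{m\log m})$ time for any alphabet. Often only distances up to a threshold $k$ matter, and larger ones need just be reported as such. For this $k$-mismatch problem, Landau and Vishkin~\cite{LV} achieved $\bigo(nk)$ time, Amir et al.~\cite{ALP} achieved $\tildeo(n\sqrt k)$, and Clifford et al.~\cite{CFPSS} achieved $\tildeo(n+nk^2/m)$. Gawrychowski and Uzna\'nski~\cite{GU} subsumed these bounds with a trade-off of $\tildeo(n+nk/\sqrt m)$.

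Since then only the logarithms have changed~\cite{CGKKP,CJVX,JX}. The best known bounds, both randomized, are $\bigo(n+nk/\sqrt m)$ for $k$ mismatches and $\bigo(n\sqrt m)$ for all distances, by Chan et al.~\cite{CJVX}. The trade-off is optimal for combinatorial algorithms under the combinatorial matrix multiplication conjecture~\cite{GU}. Whether fast matrix multiplication helps in computing exact distances was left open in~\cite{CJVX}.

\paragraph{Results.}
We show that it does. For an absolute constant $\eps>0$, we solve $k$-mismatch pattern matching deterministically in time
\[
\tildeo\Big(n+n\,\big(k/\sqrt m\big)^{1-\eps}\Big).
\]
Thus the exponent of the known trade-off drops at every point where it is not already that of linear time. For $k=m$ we get all distances in $\tildeo(nm^{1/2-\eps/2})$ time. The same bound holds with wildcards, for less-than matching and for the $L_1$ distance. The $\tildeo(n\sigma)$ bound also improves polynomially whenever $\sigma=m^{\Omega(1)}$.

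The algorithm computes a sum of products of sparse polynomials. We prove that this problem is equivalent to $k$-mismatch pattern matching for every $k$, up to logarithmic factors and randomization.

We do not determine the optimal exponent. Our $\eps$ is very small and we have not computed it. We also leave open whether near-linear time is possible for some $k=m^{1/2+\Omega(1)}$. When $k$ is at most a polylogarithmic factor above $\sqrt m$, the algorithm of~\cite{CJVX} remains the fastest.

\paragraph{Related work.}
Approximating the distances is known to be easier. Karloff~\cite{Kar} obtained a constant factor in near-linear time, and matrix multiplication was used for finer approximations in~\cite{CGKKP,CJVX}. The most recent results are due to Fischer et al.~\cite{FKN} and Uzna\'nski~\cite{UznApx}. The latter approximates the same sums of sparse products that we compute exactly.

Alman and Vassilevska Williams~\cite{AV} recently broke the quadratic barrier for 3SUM by computing selected entries of a thin matrix product. Our division of the work into a sparse part and a small dense part is in the spirit of their algorithm, although we use none of their results.

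A matrix is \emph{non-rigid} if it is the sum of a sparse matrix and a matrix of low rank. Alman and Williams~\cite{AW} proved this for the Walsh--Hadamard matrix, and Dvir and Liu~\cite{DL} for Fourier and Toeplitz matrices. Non-rigidity has been used to construct smaller linear circuits~\cite{Alm,AR}. The theorem of Dvir and Liu lowers the rank by a subpolynomial factor, while we need a polynomial one. We obtain it by combining their diagonalization argument with an expansion of a Kronecker power, a device familiar from~\cite{Alm,Kiv}. Polynomial savings in rank with the error measured in norm, rather than by sparsity, appear in the work of Malykhin~\cite{Mal}.

\paragraph{Overview of the techniques.}
The periodicity arguments of~\cite{CFPSS,GU} leave us with a sum $\sum_c f_cg_c$, with one product per letter, of polynomials of degree $\bigo(m)$ that have $\bigo(k)$ monomials altogether. The difficult case is that of $C=k/\sqrt m$ letters with about $\sqrt m$ monomials each. Then a single product takes about $m$ steps both by brute force and by FFT, and it may have $\Omega(m)$ monomials. So we can afford to write down neither the individual products nor the Fourier transforms of their factors.

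Instead we keep each transform in a compressed form. We view it as a multidimensional transform with short sides, and split the Fourier matrix of each side into a sparse part and a low-rank part. The transform of a sparse polynomial then becomes a sparse vector plus a few vectors that are compressed along one side. All of these take polynomially less than $m$ time to find.

In the pointwise product of two transforms, the terms involving a sparse vector are evaluated directly. A product of two compressed vectors involves at most two sides. Once the other coordinates are fixed, summing over the letters is a matrix product whose inner dimension $C$ is much larger than its outer dimensions. Such a product costs little more than reading its input, and this input is compressed.

\section{Upper bound}

We use a word RAM with $\Theta(\log n)$-bit words, in which a letter fits in a word. Strings are indexed from $0$, we assume $1\le k\le m\le n$, and $\tildeo$ hides factors polylogarithmic in $m$. Our main result is the following.

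\begin{theorem}\label{thm:main}
There is a constant $\eps>0$ such that $k$-mismatch pattern matching can be solved deterministically in $\tildeo(n+n(k/\sqrt m)^{1-\eps})$ time.
\end{theorem}

The text can be covered by $\bigo(n/m)$ overlapping fragments of length at most $2m$ so that every alignment falls within one of them. Hence we consider a pattern $P$ of length $m$ and a text $T$ of length at most $2m$. After sorting, the letters are integers of size $\bigo(m)$. We pass to the following algebraic problem.

\begin{definition}
For $k\le m$, an instance of $\SP(m,k)$ is a list of pairs $(f_c,g_c)$ of polynomials of degree less than $m$, with integer coefficients of absolute value $m^{\bigo(1)}$. The polynomials are given by their monomials, of which there are at most $k$ in total. The task is to compute $\sum_c f_cg_c$.
\end{definition}

\paragraph{From mismatches to polynomials.}
The next lemma restates the kernelization of~\cite{CFPSS,GU}, using differences along the period as in~\cite{CKP,CGKKP}. We include a proof to have it in the form we need.

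\begin{lemma}\label{lem:kernel}
If $|T|\le 2m$, then $k$-mismatch pattern matching reduces, deterministically and in $\tildeo(m)$ time, to at most one instance of $\SP(50m,50k)$.
\end{lemma}

\begin{proof}
The deterministic version of Karloff's algorithm~\cite{Kar} approximates all distances within a factor of $2$ in $\tildeo(m)$ time. It gives a set of \emph{candidate} alignments that contains every alignment with at most $k$ mismatches and none with more than $2k$. If every two candidates are more than $k$ apart, there are at most $m/k+1$ of them. We check each with $\bigo(k)$ longest common extension queries~\cite{LV}, in $\tildeo(m)$ total time.

Otherwise there are candidates $i$ and $i+\ell$ with $1\le\ell\le k$. They align $P[j+\ell]$ and $P[j]$, respectively, with the same letter of the text. Hence $P[j]\ne P[j+\ell]$ for at most $4k$ indices $0\le j<m-\ell$. Trim $T$ so that its first and last alignments are candidates. Now the prefix and the suffix of $T$ of length $m$ cover $T$, and each is within distance $2k$ of $P$.

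Extend both strings by blanks in both directions, and call $j$ a \emph{break} of a string $X$ if $X[j]\neq X[j-\ell]$. The pattern has at most $4k+2\ell\le 6k$ breaks. In the text, at most $4k+2\cdot 2k=8k$ breaks have both $j-\ell$ and $j$ in the prefix, and the same holds for the suffix. Any other break either involves a blank or satisfies $m\le j<m+\ell$, which gives at most $3\ell$ more. So $T$ has at most $19k$ breaks.

For every letter $c$ put
\[
f_c=(1-x^\ell)\sum_{j:\,T[j]=c}x^j,\qquad
g_c=(1-x^\ell)\sum_{j:\,P[j]=c}x^{m-1-j}.
\]
The nonzero coefficients are $\pm1$. Each comes from a break, and a break accounts for at most two of them. So there are at most $50k$ monomials, all of degree less than $3m$. We have $\sum_c f_cg_c=(1-x^\ell)^2H(x)$, where the coefficient of $x^{m-1+i}$ in $H$ is the number of matches at alignment $i$. Two divisions by $1-x^\ell$ recover $H$ in $\bigo(m)$ time.
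\end{proof}

\paragraph{Splitting the Fourier matrix.}
Let $F_p$ be the $p\times p$ matrix with $F_p[a,b]=e^{2\pi\ii ab/p}$ for $0\le a,b<p$. Call a matrix \emph{$s$-sparse} if every row and every column has at most $s$ nonzero entries.

\begin{lemma}[Dvir and Liu~\cite{DL}]\label{lem:dl}
There are constants $c_1,c_2>0$ such that, for every $\theta>0$ and every sufficiently large $Q$, the matrix $F_Q$ is the sum of a $Q^\theta$-sparse complex matrix and a matrix of rank at most $Q/\exp(\theta^{c_1}(\log Q)^{c_2})$.
\end{lemma}

We apply this to a single matrix of constant size. Writing indices in a fixed base and ignoring carries loses a constant factor per digit, independent of the base. Lemma~\ref{lem:dl} gains an arbitrarily large constant factor per digit, so the net gain is polynomial.

\begin{lemma}\label{lem:split}
For every $0<\eta<1$ there is $0<\delta<1$ such that, for every sufficiently large $p$,
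\[
F_p=S+UV,
\]
where $S$ is $p^\eta$-sparse, $U$ is $p\times r$, $V$ is $r\times p$, and $r\le p^{1-\delta}$. The entries of $S,U,V$ have modulus $p^{\bigo(1)}$ and can be computed to $b$ bits in $(pb)^{\bigo(1)}$ time.
\end{lemma}

\begin{proof}
Let $\theta=\eta/20$. By Lemma~\ref{lem:dl} we can fix an even constant $Q=2h$, with $h\geq 2$ and $Q^\theta\ge4$, such that
\[
F_Q=A+U_0V_0,
\]
where $A$ is $Q^\theta$-sparse and $U_0$ has $r_0\le 8^{-1/\theta}Q$ columns. Once the support of $A$ is fixed, this is a solvable system of polynomial equations with algebraic coefficients. By the Nullstellensatz we may take all entries to be algebraic, and these constants are built into the algorithm.

Let $d=\lceil\log_h p\rceil$, so $p\le h^d<hp$, and let $\Phi=F_Q^{\otimes d}$. Expand $\Phi=\sum_{J\subseteq\{1,\dots,d\}}\Phi_J$, where the Kronecker product $\Phi_J$ has $U_0V_0$ at the positions in $J$ and $A$ at the others. Let $\Phi'$ be the sum of the terms with $|J|\le\theta d$, and $\Phi''$ the sum of the remaining terms. Each term of $\Phi'$ is $Q^{2\theta d}$-sparse, so $\Phi'$ is $2^dQ^{2\theta d}$-sparse. Each term of $\Phi''$ is explicitly a product of two matrices with inner dimension
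\[
r_0^{|J|}Q^{d-|J|}\le 8^{-|J|/\theta}Q^d\le 8^{-d}Q^d.
\]
Concatenating these factorizations gives one of $\Phi''$ with inner dimension at most $2^d8^{-d}Q^d=(h/2)^d$.

Put $\psi(t)=e^{\pi\ii t^2/p}$. Then $F_p[a,b]=\psi(a+b)/(\psi(a)\psi(b))$, so up to scaling rows and columns by numbers of modulus $1$ it suffices to split the Hankel matrix $Z[a,b]=\psi(a+b)$. Identify $\mathbb Z_Q$ with $\{0,\dots,Q-1\}$, and for $w\in\mathbb Z_Q^d$ let $\zeta(w)=\psi(\sum_{j=1}^d w_jh^{j-1})$. Let $\vec a\in\mathbb Z_Q^d$ be the vector of base-$h$ digits of $a<p$. Two digits sum to less than $Q$, so $Z[a,b]=\zeta(\vec a+\vec b)$. By Fourier inversion,
\[
\zeta(u+v)=(\Phi D\Phi)[u,v]\qquad\text{for all }u,v\in\mathbb Z_Q^d,
\]
where $D$ is diagonal with $D[\xi,\xi]=Q^{-d}\sum_w\zeta(w)e^{-2\pi\ii\langle\xi,w\rangle/Q}$. Hence $Z$ is a submatrix of
\[
\Phi D\Phi=\Phi'D\Phi'+\big(\Phi''D\Phi+\Phi'D\Phi''\big).
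\]
For $p\ge h$, the number of nonzero entries in a row or column of $\Phi'D\Phi'$ is at most
\[
4^dQ^{4\theta d}\le Q^{5\theta d}\le h^{10\theta d}\le(hp)^{\eta/2}\le p^\eta .
\]
The bracket has a factorization with inner dimension at most $2(h/2)^d\le 2h\,p^{1-1/\log_2h}$. For $\delta=1/(2\log_2h)$ and large $p$, this is at most $p^{1-\delta}$.

All matrices above have dimensions $p^{\bigo(1)}$. They are given by explicit sums and products of roots of unity and fixed constants, and their entries have modulus $2^{\bigo(d)}=p^{\bigo(1)}$. This gives the last claim.
\end{proof}

\paragraph{Summing products of sparse polynomials.}
The second external ingredient says that a long and narrow matrix product costs almost the same as reading the matrices.

\begin{lemma}[Lotti and Romani~\cite{LR}]\label{lem:mm}
For every $\tau>0$ there is an integer $\kappa\ge1$ such that an $a\times a^\kappa$ matrix and an $a^\kappa\times a$ matrix can be multiplied with $\bigo(a^{\kappa+1+\tau})$ operations, by a recursive bilinear algorithm over $\mathbb Q$.
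\end{lemma}

See~\cite{UznMM} for a recent quantitative version, which we do not need. Cutting the inner dimension into blocks, we can multiply an $a\times C$ matrix by a $C\times a$ matrix with $\bigo(Ca^{1+\tau})$ operations whenever $C\ge a^\kappa$. We now come to the main step.

\begin{theorem}\label{thm:products}
For every $0<\rho<1$ there is $\gamma>0$ with the following property. Let $C\le m$, and let $f_1,g_1,\dots,f_C,g_C$ be polynomials of degree less than $m$, each with at most $m^{1-\rho}$ monomials and with integer coefficients of absolute value $m^{\bigo(1)}$. Then $\sum_{c=1}^Cf_cg_c$ can be computed deterministically in $\tildeo(mC^{1-\gamma})$ time.
\end{theorem}

\begin{proof}
We first count operations on complex numbers, and deal with precision at the end.

\medskip\noindent\emph{Parameters.}
Take $\delta$ from Lemma~\ref{lem:split} for $\eta=\rho/2$, and $\kappa$ from Lemma~\ref{lem:mm} for $\tau=\delta/4$. Let $q=\lfloor C^\lambda\rfloor$, where the constant $0<\lambda\le\min\{\rho/6,\,1/(4\kappa)\}$ is so small that Lemma~\ref{lem:split} takes $\tildeo(m)$ time for $p\le2q$ and polylogarithmic $b$. We may assume that $m$ is large. If $q<\log^2m$, then $C$ is polylogarithmic and we compute every product by FFT. Otherwise we have
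\begin{equation}\label{eq:q}
q^3\le m^{\rho/2},\qquad C\ge(2q)^{2\kappa},
\end{equation}
and the interval $[q,2q]$ contains more than $\log_2(2m)$ primes.

Let $q_1<q_2<\cdots$ be these primes, and let $B=\bigo(\log m)$ be the largest index with $q_1\cdots q_B\le2m$. Let $q_0$ be the smallest power of two for which $N=q_0q_1\cdots q_B\ge2m$. Then $N<4m$. Also $q_0<4q$, because $q_1\cdots q_B>m/q$.

By the Chinese remainder theorem, we can regard a polynomial of degree less than $N$ as a vector indexed by $\mathbb Z_{q_0}\times\dots\times\mathbb Z_{q_B}$. Let $F=F_{q_0}\otimes\dots\otimes F_{q_B}$ be the Fourier transform of this group. All our products have degree less than $N$, so
\[
F\Big(\sum_cf_cg_c\Big)=\sum_cFf_c\odot Fg_c,
\]
where $\odot$ is the entrywise product. It suffices to compute the right-hand side and apply $F^{-1}$ once.

\medskip\noindent\emph{Compressed transforms.}
For $1\le i\le B$ write $F_{q_i}=S_i+U_iV_i$ as in Lemma~\ref{lem:split}, with inner dimension $r_i\le q_i^{1-\delta}$. Put $S_0=F_{q_0}$ and
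\begin{align*}
S&=S_0\otimes S_1\otimes\dots\otimes S_B,\\
W_i&=S_0\otimes\dots\otimes S_{i-1}\otimes V_i\otimes F_{q_{i+1}}\otimes\dots\otimes F_{q_B}.
\end{align*}
Let $E_i$ be the map that applies $U_i$ along coordinate $i$ and the identity along all other coordinates. Replacing the factors $F_{q_i}$ by $S_i$ one at a time gives the telescoping identity
\begin{equation}\label{eq:tele}
F=S+L,\qquad L=\sum_{i=1}^BE_iW_i .
\end{equation}

Let $f$ be any of the input polynomials. We apply $S_0,S_1,\dots,S_B$ to it in turn, keeping a sorted list of the entries that may be nonzero. By~\eqref{eq:q}, the length of this list never exceeds
\[
m^{1-\rho}\,q_0\,(q_1\cdots q_B)^{\rho/2}=\bigo(m^{1-\rho/2}q)=\bigo(m/q^2).
\]
Hence $Sf$ and all intermediate lists are found in $\tildeo(m/q)$ time.

To find $W_if$, take the list obtained after applying $S_{i-1}$. Apply $V_i$ to it, at a cost of $\bigo(q)$ per listed entry, and write the result to an array of size $Nr_i/q_i\le N/q^\delta$. Then run FFTs along the coordinates $i+1,\dots,B$ of this array. Altogether, we obtain $Sf$ and $W_1f,\dots,W_Bf$ in $\tildeo(m/q^\delta)$ time. From them, any single entry of $Lf$ can be computed in $\tildeo(q)$ time, since a row of $E_i$ has at most $r_i$ nonzero entries.

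\medskip\noindent\emph{Terms with a sparse factor.}
By~\eqref{eq:tele},
\[
Ff_c\odot Fg_c=\big(Sf_c\odot Sg_c+Sf_c\odot Lg_c+Lf_c\odot Sg_c\big)+Lf_c\odot Lg_c .
\]
The bracket vanishes outside the $\bigo(m/q^2)$ positions listed for $Sf_c$ or $Sg_c$. We evaluate it at each of them and add it to the result. This takes $\tildeo(m/q)$ time for every $c$.

\medskip\noindent\emph{Terms with two compressed factors.}
It remains to compute, for each of the $B^2$ pairs $(i,j)$, the vector
\begin{equation}\label{eq:pair}
\sum_{c=1}^C E_iW_if_c\odot E_jW_jg_c .
\end{equation}
Let $t=1$ if $i=j$ and $t=2$ otherwise. Fix the values of all coordinates other than $i$ and $j$; there are at most $N/q^t$ ways to do so. Let $u_c$ and $v_c$ be the corresponding slices of $W_if_c$ and $W_jg_c$. Their lengths are $r_iq_j$ and $q_ir_j$ if $i\neq j$, and both are $r_i$ if $i=j$. In either case they are at most $a=\lfloor(2q)^{t-\delta}\rfloor$.

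We compute the matrix $M=\sum_cu_cv_c^{\mathsf T}$. After padding, this is a product of an $a\times C$ and a $C\times a$ matrix, and $C\ge a^\kappa$ by~\eqref{eq:q}. So it costs
\[
\bigo\big(Ca^{1+\delta/4}\big)=\bigo\big(Cq^{\,t-\delta+t\delta/4}\big)=\bigo\big(Cq^{\,t-\delta/2}\big)
\]
operations. Over all slices, this is $\bigo(Cm/q^{\delta/2})$.

The matrix $M$ determines the corresponding slice of~\eqref{eq:pair}. For $i\ne j$, the entry with coordinates $\xi_i,\xi_j$ equals
\[
\sum_{y<r_i}\ \sum_{z<r_j}U_i[\xi_i,y]\;U_j[\xi_j,z]\;M\big[(y,\xi_j),(\xi_i,z)\big].
\]
For $i=j$, the entry with coordinate $\xi_i$ equals $\sum_{y,z<r_i}U_i[\xi_i,y]\,U_i[\xi_i,z]\,M[y,z]$. These sums no longer involve $c$. They take $\bigo(q^2)$ operations per entry, so $\bigo(mq^2)$ in total.

Adding up all steps, we use $\tildeo(Cm/q^{\delta/2}+mq^2)$ operations. Since $q=\Theta(C^\lambda)$ and $q^2\le C^{1/3}$, this is $\tildeo(mC^{1-\gamma})$ for $\gamma=\lambda\delta/2$.

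\medskip\noindent\emph{Precision.}
We use fixed-point numbers with $b$ bits after the point. The computation has $\bigo(\log m)$ consecutive stages, where a stage is a linear map along one coordinate, a summation, or an entrywise or matrix product. Each output of a stage is a sum of $m^{\bigo(1)}$ terms. Each term is a constant of modulus $m^{\bigo(1)}$ times one or two earlier values, and two values are multiplied only once along any path. Hence all values have modulus $2^{\bigo(\log^2m)}$.

The matrix products are performed exactly on the rounded inputs, by clearing denominators in Lemma~\ref{lem:mm}. So are the convolutions to which the Fourier transforms reduce through the identity $F_p[a,a']=\psi(a+a')/(\psi(a)\psi(a'))$. Consequently, a stage turns an absolute error $e\le1$ into at most $2^{\bigo(\log^2m)}(e+2^{-b})$. For a suitable $b=\Theta(\log^3m)$ the final error is below $1/2$, and rounding gives the exact integer coefficients. Every operation takes polylogarithmic time.
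\end{proof}

\paragraph{Light, medium and heavy letters.}
We insert Theorem~\ref{thm:products} between the two cases of the classical frequency split~\cite{Abr,GU}.

\begin{lemma}\label{lem:sp}
There is a constant $\eps>0$ such that $\SP(m,k)$ can be solved deterministically in $\tildeo(m+m(k/\sqrt m)^{1-\eps})$ time.
\end{lemma}

\begin{proof}
Let $K=k/\sqrt m\le\sqrt m$. If $K\le1$, multiplying monomials one pair at a time takes $\tildeo(m+k^2)=\tildeo(m)$ time. Otherwise take $\gamma\le1/2$ from Theorem~\ref{thm:products} for $\rho=1/4$, and set $\eps=\gamma/2$. Let $s_c$ be the number of monomials in $f_c$ and $g_c$ together.
\begin{itemize}
\item Call $c$ \emph{light} if $s_c\le\sqrt m\,K^{-\eps}$. We multiply the light pairs directly, with at most $\sum_{c\text{ light}} s_c^2\le k\sqrt m\,K^{-\eps}=mK^{1-\eps}$ products of monomials.
\item Call $c$ \emph{heavy} if $s_c>\sqrt m\,K^{\eps}$. There are at most $K^{1-\eps}$ heavy pairs, and each is multiplied by FFT.
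\item The remaining pairs are \emph{medium}. There are at most $K^{1+\eps}\le m$ of them, and each has $s_c\le m^{3/4}$. Theorem~\ref{thm:products} sums their products in $\tildeo(mK^{(1+\eps)(1-2\eps)})=\tildeo(mK^{1-\eps})$ time.\qedhere
\end{itemize}
\end{proof}

Applying Lemmas~\ref{lem:kernel} and~\ref{lem:sp} to each of the $\bigo(n/m)$ fragments of the text proves Theorem~\ref{thm:main}.

\paragraph{Other distances and smaller alphabets.}
Several matching problems are known to reduce to Hamming distances~\cite{LUW}. As we allow integer coefficients, the reductions are short enough to give directly.

\begin{corollary}
Each of the following can be computed for all alignments $i$, deterministically and in $\tildeo(nm^{1/2-\eps/2})$ time:
\begin{enumerate}
\item the Hamming distance, even if both strings contain wildcards;
\item the number of $j$ with $P[j]<T[i+j]$, and the distance $\sum_j|P[j]-T[i+j]|$, for letters that are nonnegative integers of size $m^{\bigo(1)}$.
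\end{enumerate}
Moreover, for every $0<\alpha\le1$ there is $\gamma>0$ such that, over an alphabet of size $\sigma$ with $m^\alpha\le\sigma\le m$, all Hamming distances can be computed deterministically in $\tildeo(n\sigma^{1-\gamma})$ time.
\end{corollary}

\begin{proof}
Assume again $|T|\le2m$. The numbers of matches between ordinary letters are given by an instance of $\SP(3m,3m)$, with one pair of indicator polynomials per letter. One more convolution counts the aligned pairs without a wildcard. The difference is the Hamming distance.

We have $u<v$ exactly when, at some bit position, $u$ has $0$, $v$ has $1$, and all higher bits agree. This position is unique. Fix it, keep the letters of $P$ with bit $0$ and the letters of $T$ with bit $1$, and group them by their higher bits. The resulting $\bigo(\log m)$ instances of $\SP(3m,3m)$ count the aligned pairs $u<v$. Using the letters of one string as coefficients, we also get the sums of $u$ and of $v$ over these pairs. Together with the symmetric case $u>v$, this yields the $L_1$ distance.

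For the last claim, at most $3m^{\alpha/2}\le3\sqrt\sigma$ letters occur more than $m^{1-\alpha/2}$ times. We use an FFT for each of these, and Theorem~\ref{thm:products} with $\rho=\alpha/2$ for the others.
\end{proof}

\section{Lower bound}

We now show that nothing was lost in Lemma~\ref{lem:kernel}: a faster algorithm for $k$ mismatches would also be a faster algorithm for sums of products. The reduction uses a common padding letter, as in~\cite{GU}. For $k=\Theta(m)$, a related equivalence with a variant of 3SUM was proved in~\cite{CJVX}.

\begin{theorem}\label{thm:converse}
$\SP(m,k)$ reduces, in $\tildeo(m)$ expected time, to polylogarithmically many instances of $k$-mismatch pattern matching with a pattern of length $2m$ and a text of length less than $6m$.
\end{theorem}

\begin{proof}
Splitting the coefficients by sign and by binary digit gives $\bigo(\log^2m)$ instances with coefficients in $\{0,1\}$. In such an instance, choose independent uniform $s_c\in\{0,\dots,m-1\}$, and replace $f_c$ by $x^{s_c}f_c$ and $g_c$ by $x^{m-s_c}g_c$. The sum is multiplied by $x^m$, and all degrees are less than $2m$.

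For a fixed exponent $e$, the number of polynomials $f_c$ containing $x^e$ is a sum of independent indicators with mean at most $k/m\le1$. The same is true for the $g_c$. By the Chernoff bound, all these numbers are $\bigo(\log m)$ with probability at least $1/2$, and we repeat the choice until they are. We can then divide the monomials of the $f_c$ into $\bigo(\log m)$ layers with distinct exponents within a layer, and likewise for the $g_c$.

For every pair of layers, start with $T=P=\#^{2m}$. Set $T[e]=c$ for each monomial $x^e$ of $f_c$ in the first layer, and $P[2m-1-e]=c$ for each monomial $x^e$ of $g_c$ in the second. Extend $T$ by $2m-1$ copies of $\#$ on each side. Every mismatch involves one of the at most $k$ letters other than $\#$, so all distances are at most $k$ and are reported exactly. One convolution counts the matches of $\#$ with $\#$. The remaining matches, alignment by alignment, are the coefficients contributed by this pair of layers.
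\end{proof}

As a consequence, we recover the connection with matrix multiplication from~\cite{GU,CJVX}, here for sparse integer matrices.

\begin{corollary}
Suppose that $k$-mismatch pattern matching can be solved in $\tildeo(n+n(k/\sqrt m)^\mu)$ time for some $\mu\ge0$. Then an $N\times D$ and a $D\times N$ integer matrix, given by $\bigo(N^2)$ nonzero entries of absolute value $N^{\bigo(1)}$, can be multiplied in $\tildeo(N^{2+\mu})$ expected time.
\end{corollary}

\begin{proof}
Given $X$ and $Y$, let $f_c=\sum_{i<N}X[i,c]\,x^i$ and $g_c=\sum_{j<N}Y[c,j]\,x^{jN}$. The coefficient of $x^{i+jN}$ in $\sum_cf_cg_c$ is $(XY)[i,j]$. Apply Theorem~\ref{thm:converse} with $k=m=\Theta(N^2)$.
\end{proof}

Taking $D=N$, any $\mu<1$ yields truly subcubic matrix multiplication. In this sense, an ingredient such as Lemma~\ref{lem:mm} is unavoidable in Theorem~\ref{thm:main}. As observed in~\cite{CJVX}, $\mu<1/2$ would even give the equality product of $N\times N$ matrices in $\bigo(N^{5/2-\Omega(1)})$ time. The best possible $\mu$ remains unknown; Theorem~\ref{thm:main} shows that it is less than $1$.

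\end{document}
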